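# Fourier–Mukai duality over a toroidal compactification of the moduli of abelian varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mukai's equivalence for the universal abelian variety was known to extend over the boundary of torus rank one. We extend it over an entire projective toroidal compactification, in every dimension and for every polarization type, with level at least 3. The kernel is an explicit Cohen–Macaulay sheaf. It follows that Fourier–Mukai duality extends over every degeneration of complex abelian varieties after an alteration of the base.

## 1. Introduction

We work over $\mathbb C$, and $D^b$ denotes the bounded derived category of coherent sheaves. An *orbifold* is a smooth separated Deligne–Mumford stack whose stabilizers are trivial outside codimension two. It is determined by its coarse space, and is called projective if that space is.

### The problem and previous results

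For an abelian scheme $A$, the Poincaré bundle $\mathcal P$ gives an equivalence $D^b(A^\vee)\simeq D^b(A)$ [Mu]. When $A$ degenerates, can one compactify $A$ and $A^\vee$ so that the equivalence extends? The question is raised by Arinkin–Fedorov [AF, §1.1] and by Bai [Ba, Question 1]. A positive answer is the content of Axioms A and C in the Maulik–Shen–Yin theory of dualizable abelian fibrations [MSY].

The best results we know are the following.

- Bridgeland–Maciocia [BM] treat fibrations of relative dimension at most two on threefolds.
- Arinkin [Ar] and Melo–Rapagnetta–Viviani [MRV] treat fine compactified Jacobians of reduced planar curves. There are extensions to compactified Prym varieties, most recently [Yu, La]. These constructions start from a curve.
- Arinkin–Fedorov [AF] treat general degenerate abelian schemes. They obtain a fully faithful functor from a non-compact dual.
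- For the universal principally polarized abelian variety, Bae–Molcho–Pixton [BMP, Theorem 1.5] obtain an autoequivalence over Mumford's partial compactification, where the **torus rank is at most one**. The recent work [BFIM] has the same restriction.

### New results

**Theorem A.** Fix $g\ge1$, a polarization type, and $\ell\ge3$. Let $A\to S^\circ$ be the universal abelian variety with level-$\ell$ structure. There are a projective orbifold toroidal compactification $S$ of $S^\circ$, projective orbifolds $X,Y$ over $S$ extending $A,A^\vee$, and a coherent sheaf $\overline{\mathcal P}$ on $X\times_SY$ extending $\mathcal P$, with the following properties.

1. $X$ and $Y$ are flat over $S$. Their fibres are locally products of nodes and smooth germs, and have trivial dualizing sheaf.
2. $\overline{\mathcal P}$ is maximal Cohen–Macaulay and flat over both $X$ and $Y$.
3. $\overline{\mathcal P}$ defines an equivalence $D^b(Y)\simeq D^b(X)$. This remains true after base change to any $S$-scheme of finite type, in particular on every fibre.

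For principal polarizations one can take $X=Y$.

**Corollary B.** Let $A$ be an abelian variety over the function field of a projective variety $B$. There is a smooth projective alteration $B'\to B$ over which $A$ and $A^\vee$ extend to proper Deligne–Mumford stacks, with an extension of $\mathcal P$ satisfying 1–3.

The compactification $S$ comes from a triangulation of the perfect cone decomposition. We do not assert the theorem for every toroidal model or without level structure. The total spaces in Corollary B may be singular.

Both results follow from a more general theorem. Let $S$ be a connected proper orbifold and $D=\bigcup D_i$ a simple normal crossings divisor. Let $A$ be a polarized abelian scheme over $S^\circ=S\setminus D$, and $V$ its local system of first homology groups. Assume:

**(R)** The monodromy around $D_i$ is $v\mapsto v+r_i\langle v,\gamma_i'\rangle\gamma_i$, where $r_i\ge1$ and $\gamma_i\in V$, $\gamma_i'\in V^*$ are primitive. The sign of $\gamma_i$ is chosen consistently along $D_i$.

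The torus rank at crossings is unrestricted. Put $\mathbf E=\{(i,j):1\le j\le r_i\}$. For $e=(i,j)$ write $\gamma_e=\gamma_i$ and $\gamma'_e=\gamma'_i$. For $s\in S$, let $E_s$ be the set of $(i,j)$ with $s\in D_i$.

Call $\phi\in\mathbb R^{\mathbf E}$ *generic* if $\sum n_e\phi_e\notin\frac12\mathbb Z$ for every minimal linear relation $\sum n_e\gamma_e=0$ or $\sum n_e\gamma_e'=0$ with coprime integer coefficients, supported in some $E_s$. By compactness these are finitely many conditions. Call $\phi$ *balanced* if $\sum_j\phi_{(i,j)}=0$ for all $i$.

**Theorem C.** Assume (R), and let $\phi,\psi$ be generic. There are proper orbifolds $X_\phi,Y_\psi$ over $S$ extending $A,A^\vee$, and an extension $\overline{\mathcal P}$ of $\mathcal P$, satisfying 1–3. If $S$ is projective and $\phi,\psi$ are rational and balanced, then $X_\phi,Y_\psi$ are projective. A principal polarization extends to an isomorphism $X_\phi\cong Y_\phi$.

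### The method

The key idea is Toda's [T1, §3.6], which has a precursor in [T2]. On the stack of *all* objects, semistability on one side of the duality becomes a condition on the torus weights of the Poincaré bundle on the other side.

Toda works with sheaves on curves and the Deligne pairing. A general abelian variety is not a Jacobian, so we build the stack of all objects from the monodromy instead. Its building block is the toric stack in [T1, §4.5]. On this stack the Poincaré sheaf is a product of elementary factors. Semistability of two points of $Y$ then constrains the weights of the corresponding sheaves on $X$ enough to kill all Ext groups between them (§5).

Several other ideas are borrowed. Quotients of products of Tate curves are due to Hausel–Proudfoot (see [DMS]), and the stability condition is modelled on [OS]. For unimodular configurations of vanishing cycles, our local models are shifted matroidal degenerations as in [EGS]. The use of sheaves on a real vector space resembles [FLTZ]. The depth argument in §6 follows [BM, Ar].

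## 2. One node

Let $\mathcal T$ be the toric surface with torus coordinates $(z,t)$ glued from the charts
$$\mathcal T_{k+1/2}=\operatorname{Spec}\mathbb C[u,v],\qquad u=z/t^k,\quad v=t^{k+1}/z\qquad(k\in\mathbb Z).$$
Put $\mathcal T_k=\mathcal T_{k-1/2}\cap\mathcal T_{k+1/2}$. The fibre $C=\{t=0\}$ is an infinite chain of projective lines $C_k$, with $\operatorname{ord}_{C_k}z=k$. In the chart above, $C_k=\{v=0\}$ and $C_{k+1}=\{u=0\}$.

The group $\mathbb C^*$ scales $z$, so $u$ and $v$ have weights $1$ and $-1$. The automorphism $\sigma(z,t)=(tz,t)$ sends $C_k$ to $C_{k+1}$.

A point of $C$ has *type* $k$ if it is a smooth point on $C_k$, and type $k+\frac12$ if it is the node $C_k\cap C_{k+1}$. Decompose $\mathbb R$ into the cells
$$J(k)=(k-\tfrac12,k+\tfrac12),\qquad J(k+\tfrac12)=\{k+\tfrac12\}.$$
For $x\in C$ of type $c$ put $J(x)=J(c)$. For $x\in\mathcal T\setminus C$ put $J(x)=\mathbb R$.

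Over $|t|<1$, define $\mu:\mathcal T\to\mathbb R$ on the region $|u|,|v|\le1$ of each chart by
$$\mu=k+\frac12+\frac{|v|-|u|}{2(1-|t|)}.$$
These regions cover, and the formulas agree on overlaps. The function $\mu$ is continuous and $S^1$-invariant, $\mu\circ\sigma=\mu+1$, and $(\mu,t)$ is proper over $|t|<1$. The function $\tau\mapsto\mu(\exp(-\tau)x)$ has image $J(x)$, and is strictly increasing unless $x$ is a node.

On $\mathcal T\times_{\mathbb C}\mathcal T$, with coordinates $(z,w,t)$, let $\mathcal K$ be the sheaf of rational functions $f$ that are regular off $t=0$ and satisfy
$$\operatorname{ord}_{C_k\times C_l}f\ge kl\qquad\text{for all }k,l.$$
It is equivariant for both copies of $\mathbb C^*$, and it is preserved by
$$f\mapsto w^{-1}(\sigma\times1)^*f,\qquad f\mapsto z^{-1}(1\times\sigma)^*f.\tag{1}$$
For $y\in C$, let $K_y$ be the $\mathbb C^*$-equivariant sheaf $\mathcal K|_{C\times\{y\}}$.

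**Lemma 2.1.** The sheaf $\mathcal K$ is flat over both factors. Let $y$ have type $c$. If $c\in\mathbb Z$, then $K_y$ is free on a generator of weight $c$. Otherwise, on each chart,
$$K_y=\mathbb C[u]e_+\oplus\mathbb C[v]e_-,$$
where $ve_+=ue_-=0$ and $e_\pm$ has weight $c\pm\frac12$.

*Proof.* The chart $\mathcal T_{k+1/2}\times_{\mathbb C}\mathcal T_{l+1/2}$ is $\{uv=u'v'\}$. The function $z^lw^kt^{-kl}$ has order $k'l'-(k'-k)(l'-l)$ on $C_{k'}\times C_{l'}$. Hence on this chart
$$\mathcal K=z^lw^kt^{-kl}\cdot(u,u').$$
The two generators $e_+,e_-$ have weights $l+1,l$, and the relations are $u'e_+=ue_-$ and $ve_+=v'e_-$. This is a matrix factorization of $uv-u'v'$. So $\mathcal K$ is maximal Cohen–Macaulay, and hence flat over each smooth factor. Setting $u'=v'=0$ gives the half-integral case. On $\mathcal T\times_{\mathbb C}\mathcal T_l$ the sheaf is generated by $z^l$. ∎

Let $\mathcal F$ be an equivariant coherent sheaf on $C$. Define a sheaf $\mathcal F^\natural$ on $\mathbb R$ that is constant on each cell $J(b)$, with stalk $\Gamma(C\cap\mathcal T_b,\mathcal F)^{\mathbb C^*}$. Its generization maps are the restriction maps.

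**Lemma 2.2.** Let $y,y'\in C$ have types $c\ne c'$. Then $\mathcal Ext^j(K_y,K_{y'})^\natural=0$ for $j>0$, and
$$\mathcal Hom(K_y,K_{y'})^\natural\cong\begin{cases}\bigoplus_{h\in\frac12+\mathbb Z}\mathbb C_{[h,h+1)}&c<c',\\[2pt] \bigoplus_{h\in\frac12+\mathbb Z}\mathbb C_{(h-1,h]}&c>c'.\end{cases}$$

*Proof.* Both sheaves are maximal Cohen–Macaulay on a Gorenstein curve. So the higher Ext sheaves vanish if either type is integral. Otherwise, resolve $\mathbb C[u]e_+$ by the periodic complex with differentials $v,u,v,\dots$. Its generators have weights $c+\frac12,c-\frac12,c+\frac12,\dots$. The higher Ext groups into $K_{y'}$ are spanned by $e'_-$ in odd degrees and by $e'_+$ in even degrees. All these classes have weight $c'-c\neq0$. The summand $\mathbb C[v]e_-$ is symmetric.

On each open cell, $\mathcal Hom^\natural$ has rank one. Suppose $c<c'$, and work at a node. The weight-preserving homomorphisms form a line. A spanning one sends the generator (respectively $e_-$) to the generator (respectively $e'_-$) times the appropriate power of $v$, and kills $e_+$ when it is present. It is generically an isomorphism on the right branch $\{u=0\}$ and generically zero on the left branch. This gives the first formula. For $c>c'$, exchange $u$ and $v$. ∎

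## 3. The local models

We work analytically until Lemma 4.2. Write $\mathbf e(x)=\exp(2\pi ix)$.

### Periods

Let $U$ be a small polydisc chart of $S$ centred at $s$. Put $U^\circ=U\setminus D$ and $E=E_s$. For $e=(i,j)\in E$, let $t_e$ be the coordinate defining $D_i$. Let $\omega$ be the polarization form on $V$.

The local monodromies are commuting symplectic transvections. Hence $\gamma'_e$ is proportional to $\omega(\cdot,\gamma_e)$, and the $\gamma_e$ are mutually orthogonal. Choose a saturated Lagrangian sublattice $N\subset V$ containing them. It is fixed pointwise by monodromy. Put
$$\Lambda=V/N,\quad M=N^*,\quad T=N_{\mathbb C}/N=\operatorname{Hom}(M,\mathbb C^*),\quad T'=N^\perp_{\mathbb C}/N^\perp=\operatorname{Hom}(\Lambda,\mathbb C^*),$$
where $N^\perp\subset V^*$. Thus $\gamma_e$ and $\gamma'_e$ are cocharacters of $T$ and $T'$. Define
$$\alpha:\Lambda\to\mathbb Z^E,\ \ \alpha_e(a)=\langle a,\gamma'_e\rangle,\qquad \beta:M\to\mathbb Z^E,\ \ \beta_e(m)=\langle \gamma_e,m\rangle .$$
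For $a\in\Lambda$ put $\hat a=\omega(a,\cdot)\in M$. This gives an isomorphism $\Lambda_{\mathbb R}\cong M_{\mathbb R}$.

Write $A=V_{\mathbb C}/(F^0+V)$, and let $\Omega:V_{\mathbb C}\to N_{\mathbb C}$ be the projection along the Hodge subspace $F^0$. Then $A=T/q(\Lambda)$ over $U^\circ$, where $q(a)=\mathbf e(\Omega a)$. The nilpotent orbit theorem [Sc] gives
$$q(a)=\epsilon(a)\prod_{e\in E}\gamma_e(t_e)^{\alpha_e(a)},\tag{2}$$
with $\epsilon(a):U\to T$ holomorphic. Formula (2) fixes our sign convention in (R).

For the appropriate sign of $\omega$, the Riemann relations say that $q(a')^{\hat a}$ is symmetric in $a,a'$ and that $-\log|q(a')^{\hat a}|$ is positive definite. Comparing with (2), we get positive integers $\kappa_e$, depending only on $i$, with
$$\beta_e(\hat a)=\kappa_e\,\alpha_e(a).\tag{3}$$

Put $Q(a,a')=-\log|\epsilon(a')^{\hat a}|$. For nonzero $a\in\ker\alpha_{\mathbb R}$, the function $Q(a,a)$ is pluriharmonic on $U$ and positive on $U^\circ$, hence positive on $U$. Multiplying the $t_e$ by a large constant adds a large multiple of $\sum\kappa_e\alpha_e^2$ to $Q$. After doing so and shrinking $U$, we may assume that $Q$ is positive definite and $|t_e|<1$ on $U$.

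Dually, $A^\vee=T'/q'(M)$, where $q'(m)^a=q(a)^m$. All the data are symmetric under exchanging $A$ and $A^\vee$.

### Stability

Let $\mathcal T^E$ be the fibre product over $U$ of the pullbacks of $\mathcal T$ along the functions $t_e$. Put $G=(\mathbb C^*)^E$. The group $G\times\Lambda$ acts on $T\times\mathcal T^E$ by
$$\rho\,(z_0,(x_e))=\Big(z_0\prod\gamma_e(\rho_e)^{-1},(\rho_ex_e)\Big),\qquad a\,(z_0,(x_e))=\big(\epsilon(a)z_0,(\sigma^{\alpha_e(a)}x_e)\big).$$
Over $U^\circ$, the map $\mathbf z=z_0\prod\gamma_e(z_e)$ is the quotient by $G$, and $a$ multiplies $\mathbf z$ by $q(a)$. So the quotient stack extends $A$. This is our stack of all objects.

Define two affine subspaces of $\mathbb R^E$:
$$L=\phi|_E+\alpha(\Lambda_{\mathbb R}),\qquad L'=\psi|_E+\beta(M_{\mathbb R}).$$
Call $x\in\mathcal T^E$ *semistable* if $J(x)=\prod J(x_e)$ meets $L$. Genericity gives:

**(G)** For $p\in L$, the forms $\alpha_e$ with $p_e\in\frac12+\mathbb Z$ are linearly independent.

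Indeed, a minimal relation among them would give $\sum n_e\phi_e=\sum n_ep_e\in\frac12\mathbb Z$.

Call $b\in(\frac12\mathbb Z)^E$ semistable if $J(b)=\prod J(b_e)$ meets $L$. Every semistable point lies in $\mathcal T_b=\prod\mathcal T_{b_e}$ for some semistable $b$. Conversely, every point of such a $\mathcal T_b$ is semistable, because (G) lets us perturb the half-integral coordinates of a point of $L$ independently. So the semistable locus $\mathcal T^E_\phi$ is the union of these open sets.

Put
$$W=T\times\mathcal T^E_\phi,\qquad X_U=[W/(G\times\Lambda)].$$
Define $W'$ and $Y_U=[W'/(G'\times M)]$ symmetrically, using $L'$ and a second copy $G'$ of $G$.

**Proposition 3.1.** $X_U$ is an orbifold, proper over $U$. It extends $A$ and satisfies property 1. The same holds for $Y_U$ and $A^\vee$.

*Proof.* Let $x$ be semistable, and let $I$ be the set of $e$ for which $x_e$ is a node. By (G), the $t_e$ with $e\in I$ are distinct coordinates. Near $x$, the space $W$ is smooth over the subspace $\{u_ev_e=t_e:e\in I\}$ of $U\times\mathbb C^{2|I|}$. So $W$ is smooth, and flat over $U$ with the stated singularities. The product of the forms $dz_e/z_e$ with an invariant volume form on $T$ is an invariant generator of $\omega_{W/U}$. Thus $\omega_{X_U/U}$ is trivial.

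For properness we use a Kempf–Ness argument. Define $\operatorname{Log}z_0\in\Lambda_{\mathbb R}$ and $\alpha^\dagger:\mathbb R^E\to\Lambda_{\mathbb R}$ by
$$Q(a,\operatorname{Log}z_0)=-\log|z_0^{\hat a}|,\qquad Q(a,\alpha^\dagger\tau)=\sum\kappa_e\tau_e\alpha_e(a).$$
An element $a\in\Lambda$ adds $a$ to $\operatorname{Log}z_0$. By (3), the element $\exp(-\tau)\in G$ subtracts $\alpha^\dagger\tau$. Consider
$$Z=\{(z_0,x):(\mu(x_e))_e=\phi|_E+\alpha(\operatorname{Log}z_0)\}\subset W.$$
It is stable under $(S^1)^E\times\Lambda$. The map $Z\to\Lambda_{\mathbb R}\times U$ given by $\operatorname{Log}$ is proper and $\Lambda$-equivariant. So this group acts properly on $Z$, with quotient proper over $U$.

Fix $(z_0,x)\in W$. Its translate by $\exp(-\tau)$ lies in $Z$ exactly when $\tau$ is a critical point of the convex function
$$\Psi(\tau)=\sum_e\kappa_e\int_0^{\tau_e}\big(\mu(\exp(-\eta)x_e)-\phi_e\big)\,d\eta+\tfrac12\|\operatorname{Log}z_0-\alpha^\dagger\tau\|_Q^2 .$$
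We claim that $\Psi$ is strictly convex and tends to $+\infty$ in every direction $\tau\ne0$. This is clear if $\alpha^\dagger\tau\ne0$.

Otherwise $\sum\kappa_e\tau_e\alpha_e=0$. By (G), $\tau_e\neq0$ for some $e\notin I$, which gives strict convexity. Choose $p\in J(x)\cap L$. Since $\sum\kappa_e\tau_e(p_e-\phi_e)=0$,
$$\frac{d}{d\eta}\Psi(\eta\tau)=\sum_e\kappa_e\tau_e\big(\mu(\exp(-\eta\tau_e)x_e)-p_e\big).$$
The terms with $e\in I$ vanish. The other terms with $\tau_e\ne0$ are positive for large $\eta$. This proves the claim.

So $\Psi$ has a unique critical point, which varies continuously with $(z_0,x)$. Thus $\mathbb R^E\times Z\to W$ is an equivariant homeomorphism. Hence $G\times\Lambda$ acts properly on $W$, with quotient proper over $U$.

The stabilizer of $(z_0,x)$ is the kernel of $(\mathbb C^*)^I\to T$. It is finite by (G) and (3). It is trivial when $I=\emptyset$, which holds outside codimension two. ∎

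## 4. The Poincaré sheaf and the global models

Write $A^\vee=V^*_{\mathbb C}/(F^{0\perp}+V^*)$. Sections of $\mathcal P$ are functions $\theta$ on $V_{\mathbb C}\times V_{\mathbb C}^*$ satisfying
$$\theta(x+v+f,\ \xi+v^*+f^*)=\mathbf e\big(\langle v,\xi\rangle+\langle x+v,f^*\rangle\big)\,\theta(x,\xi)\tag{4}$$
for $v\in V$, $v^*\in V^*$, $f\in F^0$ and $f^*\in F^{0\perp}$. Indeed, this bundle is trivialized along both zero sections, and for fixed $\xi$ it is the flat bundle with character $\mathbf e(\langle\cdot,\xi\rangle)$.

Restricting $\theta$ to $N_{\mathbb C}\times N^\perp_{\mathbb C}$ trivializes $\mathcal P$ on $T\times T'$, with functional equations
$$\theta(q(a)\mathbf z,\mathbf w)=\mathbf w^a\,\theta(\mathbf z,\mathbf w),\qquad\theta(\mathbf z,q'(m)\mathbf w)=\mathbf z^m\,\theta(\mathbf z,\mathbf w).\tag{5}$$

On $W\times_UW'$ define
$$\widetilde{\mathcal P}=\bigotimes_{e\in E}\mathcal K_e,$$
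where $\mathcal K_e$ is the pullback of $\mathcal K$ from the two $e$-th factors. By Lemma 2.1 it is flat over $W$ and $W'$, with maximal Cohen–Macaulay fibres. So it is maximal Cohen–Macaulay. It is a subsheaf of the meromorphic functions, equal to $\mathcal O$ over $U^\circ$.

We have $\mathbf w^a=w_0^a\prod w_e^{\alpha_e(a)}$ and $\mathbf z^m=z_0^m\prod z_e^{\beta_e(m)}$. By (1), $\widetilde{\mathcal P}$ is therefore preserved by
$$f\mapsto\mathbf w^{-a}\,a^*f,\qquad f\mapsto\mathbf z^{-m}\,m^*f.\tag{6}$$
These operators commute with each other and with $G\times G'$, since they do so over $U^\circ$. Thus $\widetilde{\mathcal P}$ descends to a sheaf $\overline{\mathcal P}$ on $X_U\times_UY_U$. It satisfies property 2, and it extends $\mathcal P$ by (5).

**Lemma 4.1.** These constructions glue to compact orbifolds $X=X_\phi$ and $Y=Y_\psi$ over $S$, and a sheaf $\overline{\mathcal P}$ on $X\times_SY$. A principal polarization extends to $X_\phi\cong Y_\phi$.

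*Proof.* An isomorphism of orbifold models extending the identity of $A$ is unique up to unique 2-isomorphism. Also, $\overline{\mathcal P}$ is a subsheaf of the direct image of $\mathcal P$. So it suffices to check independence of the choices.

*Coordinates.* Multiplying $t_e$ by a unit changes $u$, $v$ and the generators of $\mathcal K_e$ by units. It changes the action of $\Lambda$ only by holomorphic families of elements of $G$, and likewise on the dual side. The quotients and the sheaf are unchanged.

*The centre of $U$.* Where $t_e$ is invertible, the $e$-th factor of $\mathcal T^E$ is $\mathbb C^*$ and cancels against the $e$-th factor of $G$. There $J(x_e)=\mathbb R$ and $\mathcal K_e=\mathcal O$. So we recover the construction with $e$ omitted.

*The Lagrangian.* Let $N_1$ be another choice, and put $N_0=\sum\mathbb Z\gamma_e$. We may replace $T$ by its cover $N_{\mathbb C}/N_0$ and $\Lambda$ by $V/N_0$ without changing $X_U$.

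Since all $\gamma_e'$ vanish on $N_1$, (2) shows that $\Omega:N_{1,\mathbb C}\to N_{\mathbb C}$ is holomorphic on $U$. By symmetry so is its inverse. It is the identity on $N_0$. Hence it identifies the two models, compatibly with the identity of $A$. The same holds for $Y_U$.

By (4), the two trivializations of $\mathcal P$ differ by $\mathbf e(\langle x,\xi_1\rangle)$, where $x\in N_{\mathbb C}$ and $\xi_1\in N_{1,\mathbb C}^\perp$. This function is invariant under translating $x$ by $\mathbb C\gamma_e$ and $\xi_1$ by $\mathbb C\gamma'_e$. So it does not involve the $z_e$ or $w_e$, and is a unit across the boundary. Thus $\overline{\mathcal P}$ is unchanged.

Finally, a principal polarization identifies $T$ with $T'$ and $\gamma_e$ with $\gamma'_e$. It therefore identifies the two constructions when $\psi=\phi$. ∎

**Lemma 4.2.** $X$, $Y$ and $\overline{\mathcal P}$ are algebraic. If $S$ is projective and $\phi$ is rational and balanced, then $X$ is projective. The same holds for $Y$ and $\psi$.

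*Proof.* Let $\nu\in\mathbb Q^{\mathbf E}$ be balanced. Replace $\omega$ by a multiple so that all $2\kappa_e\nu_e$ are integers. Let $\lambda:A\to A^\vee$ be induced by $x\mapsto\omega(\cdot,x)$. By (5), sections of $\mathcal L=(1,-\lambda)^*\mathcal P$ satisfy
$$\vartheta(q(a)\mathbf z)=q(a)^{-\hat a}\,\mathbf z^{-2\hat a}\,\vartheta(\mathbf z).$$
So $\mathcal L$ is a relatively ample theta bundle on $A$.

Let $\mathcal L_e$ be the line bundle on $\mathcal T$ of functions with $\operatorname{ord}_{C_k}\ge-\kappa_e(k^2-2\nu_ek)$. The operator $\vartheta\mapsto q(a)^{\hat a}\mathbf z^{2\hat a}a^*\vartheta$ maps $\bigotimes\mathcal L_e$ onto its multiple by $\prod t_e^{2\kappa_e\nu_e\alpha_e(a)}$. This monomial is $1$ because $\nu$ is balanced. So $\mathcal L$ extends to $X_U$, and the extensions glue as in Lemma 4.1.

*Algebraicity.* Take $\nu=0$. The direct image of $\mathcal L^{3}$ on $S$ is coherent, hence algebraic, and gives a relative projective embedding of $A$. So the coarse space of $X$ is Moishezon, and therefore an algebraic space [Art]. The orbifold $X$ is determined by its coarse space, so it is algebraic.

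By GAGA for proper Deligne–Mumford stacks [To], the maps to $S$ and the sheaf $\overline{\mathcal P}$ are algebraic. Over $S^\circ$ we recover the given abelian schemes, since these are determined by their variations of Hodge structure [De, 4.4.3].

*Projectivity.* Take $\nu=\phi$. It suffices to show that $\mathcal L$ is ample on a finite cover of each component of the central fibre of each $X_U$.

Let $G_0$ and $T_0$ be the kernel and image of $G\to T$, and put $\Lambda_0=\ker\alpha$. Each component has a finite cover
$$R=\Big[\Big(T\times\big(\textstyle\prod_e C_{k_e}\big)^{ss}\Big)\big/(G\times\Lambda_0)\Big].$$
This is a bundle over the compact torus $B_0=T/(T_0\cdot\epsilon(\Lambda_0))$, with fibre $[(\prod C_{k_e})^{ss}/G_0]$.

The bundle $\mathcal L_e$ has degree $2\kappa_e$ on $C_k$, and weight $-2\kappa_e(h-\phi_e)$ at the node of type $h$. By the Hilbert–Mumford criterion, a point of type $c$ is GIT-semistable for $G_0$ exactly when the box $\prod_e\big({-2\kappa_e}(\overline{J(c_e)}-\phi_e)\big)$ meets $\beta(M_{\mathbb R})$. By (3) and (G), this is our semistability condition.

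So some power $\mathcal L^r$ is very ample relative to $B_0$ on the coarse space of $R$. Its direct image is a sum of line bundles, indexed by $G_0$-invariant monomials. Each has factor of automorphy a constant times $z_0^{-2r\hat a}$, for $a\in\Lambda_0$. Each is ample because $Q>0$. Hence $\mathcal L$ is ample on $R$. ∎

## 5. Semistability gives orthogonality

Let $\Phi:D^b(Y)\to D^b(X)$ be the functor with kernel $\overline{\mathcal P}$. For $y:\operatorname{Spec}\mathbb C\to Y$ put $\mathcal O_y=y_*\mathbb C$. By flatness, $\Phi\mathcal O_y$ is a nonzero sheaf.

**Proposition 5.1.** If $y\not\cong y'$, then $R\operatorname{Hom}_X(\Phi\mathcal O_y,\Phi\mathcal O_{y'})=0$.

*Proof.* We may assume that both points lie over the centre $s$ of a chart $U$. The complex in question is a sum, over the stabilizer of $s$, of the corresponding complexes on $X_U$. So we may work with two non-isomorphic points of $Y_U$.

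Let $i:X_s\to X_U$ be the central fibre, and write $\Phi\mathcal O_y=i_*P_y$. By the Koszul resolution, $Li^*i_*P_y$ is bounded and its cohomology sheaves are sums of copies of $P_y$. It therefore suffices to prove
$$H^*\big(X_s,\mathcal Ext^j_{X_s}(P_y,P_{y'})\big)=0\qquad\text{for all }j.\tag{7}$$

Choose lifts $\tilde y=(w_0,(y_e))$ and $\tilde y'=(w_0',(y'_e))$ in $W'$. By the Künneth formula, the pullback of this Ext sheaf to $W_s$ is a finite sum of equivariant sheaves
$$\mathcal O_T\boxtimes\big(\boxtimes_e\mathcal F_e\big),\qquad\mathcal F_e=\mathcal Ext^{j_e}(K_{y_e},K_{y'_e}).$$
We treat each summand separately.

**Step 1: reduction to $T$-invariants.** The stack $[W_s/G]$ is covered by the quotients of the affine varieties $T\times\prod(C\cap\mathcal T_{b_e})$, with $b$ semistable. These quotients have Stein coarse spaces, and their nonempty intersections are of the same form. So the cohomology in (7) is computed by the Koszul complex of $\Lambda\cong\mathbb Z^g$ with coefficients in the Čech complex of this cover.

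This is a complex of Fréchet spaces. Its cohomology is finite-dimensional because $X_s$ is compact, so its differentials have closed image. The maximal compact subgroup of $T$ acts on it by translating $z_0$. Every cocycle is the limit of its Fejér sums. So it suffices to show that each weight subcomplex is exact.

The second operator in (6) identifies the sheaves attached to $\tilde y'$ and $m\tilde y'$. It involves the factor $z_0^{-m}$, so it shifts $T$-weights by $-m$. Since $y\not\cong y'$, no $m\tilde y'$ lies in the $G'$-orbit of $\tilde y$. We are reduced to proving that the *$T$-invariant* subcomplex is exact whenever $\tilde y'\notin G'\tilde y$.

**Step 2: a sheaf on $L$.** Put
$$F=\big(\boxtimes_e\mathcal F_e^\natural\big)\big|_L .$$
The $(T\times G)$-invariant sections on the chart $b$ form the space $\bigotimes_e\Gamma(C\cap\mathcal T_{b_e},\mathcal F_e)^{\mathbb C^*}$. This is the stalk of $F$ on the cell $L\cap J(b)$.

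The open stars of these cells cover $L$, with the same intersection pattern as the charts. On the star of a cell, the sections of $F$ are its stalk on that cell, and there is no higher cohomology. Hence the invariant subcomplex computes
$$R\Gamma\big(\Lambda,R\Gamma(L,F)\big).\tag{8}$$
Let $c,c'\in(\frac12\mathbb Z)^E$ be the types of $\tilde y,\tilde y'$.

**Step 3: the case $c\ne c'$.** Both points are semistable on the dual side. So there are $p\in J(c)\cap L'$ and $p'\in J(c')\cap L'$. Then $p'-p\in\beta(M_{\mathbb R})$, and by (3) the nonzero vector
$$d=\big(\kappa_e^{-1}(p'_e-p_e)\big)_{e\in E}$$
is parallel to $L$. Restrict the factors of $F$ to a line in $L$ parallel to $d$, oriented by $d$.

- If $c_e<c_e'$, then $d_e>0$. By Lemma 2.2 the factor is zero or a sum of sheaves $\mathbb C_{[\eta,\eta')}$.
- If $c_e>c'_e$, then $d_e<0$. The intervals in Lemma 2.2 are traversed backwards, so the factor has the same form.
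- If $c_e=c'_e\in\mathbb Z$, then $\mathcal F_e$ is $\mathcal O_C$ or zero, so the factor is constant.
- If $c_e=c'_e\notin\mathbb Z$, then $d_e=0$, so the factor is constant on the line.

Choose $e$ with $c_e\neq c'_e$. Lemma 2.2 writes $F$ as a locally finite sum of sheaves $F_h$, each supported in a slab where the $e$-th coordinate is bounded. The projection $L\to L/\mathbb Rd$ is proper on such a slab.

On each fibre of this projection, $F_h$ is a finite sum of sheaves $\mathbb C_{[\eta,\eta')}$ on bounded intervals, because an intersection of such intervals has the same form. These sheaves have no cohomology on $\mathbb R$. Proper base change gives $R\Gamma(L,F_h)=0$. Hence $R\Gamma(L,F)=0$.

**Step 4: the case $c=c'$.** Acting by $G'$, we may assume $y_e=y'_e$ for all $e$. Put $I=\{e:c_e\notin\mathbb Z\}$ and $\chi=w_0/w_0'\in\operatorname{Hom}(\Lambda,\mathbb C^*)$.

Since $\tilde y'\notin G'\tilde y$, the character $\chi$ is not in the image of $(\mathbb C^*)^I\to T'$. That image consists of the characters trivial on $\bigcap_{e\in I}\ker\alpha_e$. So there is $a\in\Lambda$ with $\alpha_e(a)=0$ for all $e\in I$ and $\chi(a)\ne1$.

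For $e\notin I$ we may assume that $\mathcal F_e=\mathcal End(K_{y_e})=\mathcal O_C$. Its identity section is invariant under shifts. Thus $F$ is pulled back along the affine map $L\to\mathbb R^I$, which $a$ preserves. By (6), $a$ acts on $H^*(L,F)$ by the scalar $\chi(a)^{\pm1}\ne1$. An element of an abelian group acts trivially on group cohomology, so (8) vanishes. ∎

## 6. Proof of Theorem C

Only property 3 remains. We use three standard facts.

- Grothendieck–Serre duality holds for proper Deligne–Mumford stacks [Ni].
- Colimit-preserving functors between their quasi-coherent categories correspond to kernels on the product, and natural transformations correspond to morphisms of kernels. The same holds for $S$-linear functors and the fibre product. This is [BFN, Theorem 1.2], which applies by [HR].
- On a smooth variety, a complex of vector bundles in degrees $[-n,0]$ that is exact outside codimension $n$ resolves a Cohen–Macaulay sheaf, which is zero or of pure codimension $n$. This is the Peskine–Szpiro acyclicity lemma.

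Let $n=\dim X=\dim Y$. Let $\Phi^L$ be the left adjoint of $\Phi$, let $\mathcal Q\in D^b(Y\times Y)$ be the kernel of $\Phi^L\Phi$, and let
$$\varepsilon:\mathcal Q\to\Delta_*\mathcal O_Y$$
be the counit.

The derived fibre of $\mathcal Q$ at $(y,y')$ is dual to $R\operatorname{Hom}_X(\Phi\mathcal O_y,\Phi\mathcal O_{y'})$. Both arguments are sheaves, so the latter complex lies in degrees $[0,n]$. By Proposition 5.1 it vanishes off the image of $\Delta$, which has codimension $n$. Hence $\mathcal Q$ is a Cohen–Macaulay sheaf of pure dimension $n$. So is $\Delta_*\mathcal O_Y$, since $\Delta$ is finite.

Let $Y^\flat\subset Y$ be the open set with trivial stabilizers. Over $Y^\flat$, the sheaf $\mathcal Q$ is Cohen–Macaulay with support finite over the first factor. So $p_{1*}\mathcal Q$ is a vector bundle there, with fibre $\Gamma(\Phi^L\Phi\mathcal O_y)$ at $y$. Its rank is one, by Mukai's theorem for the abelian scheme over $S^\circ$.

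The fibre of $p_{1*}\varepsilon$ at $y$ is given by the counit $\Phi^L\Phi\mathcal O_y\to\mathcal O_y$. This is adjoint to the identity of the nonzero sheaf $\Phi\mathcal O_y$, so it is nonzero. Thus $p_{1*}\varepsilon$, and hence $\varepsilon$, is an isomorphism over $Y^\flat$.

The complement of $Y^\flat$ has codimension at least two, and both sheaves are Cohen–Macaulay. So $\varepsilon$ is an isomorphism everywhere.

Thus the kernel $\overline{\mathcal P}$ has a left inverse under convolution. The construction is symmetric in $X$ and $Y$, so the transposed kernel also has a left inverse. Transposing back gives a right inverse of $\overline{\mathcal P}$. Hence $\Phi$ is an equivalence.

By duality, its inverse has kernel $\overline{\mathcal P}^\vee\otimes\omega_{Y/S}[g]$ on the Gorenstein stack $X\times_SY$. The sheaf $\overline{\mathcal P}^\vee$ is again maximal Cohen–Macaulay, so it is flat over $X$ and $Y$. The two relative convolutions of these kernels are the structure sheaves of the relative diagonals.

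Everything is flat over $S$, so these identities survive any base change. The base-changed kernels are shifts of coherent sheaves flat over both factors, so their functors preserve $D^b$. This proves property 3. ∎

## 7. The universal family

**Proof of Theorem A.** Let $(V,\omega)$ be the lattice of the given polarization type. Let $\Gamma\subset\operatorname{Sp}(V,\omega)$ be the subgroup acting trivially on $V/\ell V$. It is neat, and $S^\circ=\Gamma\backslash\mathbb H_g$.

We recall the facts we need from [AMRT]. A toroidal compactification is given by compatible admissible decompositions of the positive cones in $\operatorname{Sym}^2N_{\mathbb R}$, for all saturated isotropic $N\subset V$. Here $x\otimes x$ acts on $V$ as $v\mapsto\omega(v,x)x$.

The *perfect cone decomposition* is one such choice, and it gives a projective compactification. Its cones are spanned by the tensors $x\otimes x$, where $x$ runs over the shortest nonzero vectors of a positive definite form on $N$. In particular every ray has rank one.

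Label the ray through $x\otimes x$, with $x$ primitive, by $\pm x\bmod\ell$. Distinct rays of one cone have distinct labels. Indeed, if $x\ne x'$ were shortest vectors with $x\equiv x'\bmod\ell$, then $(x-x')/\ell$ would be a nonzero vector of $N$ of length at most $2|x|/\ell<|x|$.

Order the finite set of labels. For each label in turn, take the star subdivision at all rays with that label. A cone contains at most one such ray, so each step is well defined, $\Gamma$-invariant and projective. The result is simplicial and has no new rays.

The corresponding projective compactification has abelian quotient singularities. Let $S$ be its orbifold. In a chart of $S$, the boundary branches are coordinate hyperplanes indexed by the rays of a cone. The monodromy around a branch is $1+c\,x\otimes x\in\Gamma$ for some $c\neq0$, where $x\otimes x$ spans its ray.

Labels are constant along boundary components, and branches through one point have different labels. So the boundary has simple normal crossings. Since $x\not\equiv-x\bmod\ell$, choosing one element of each label fixes the signs of the vanishing cycles consistently. Thus (R) holds. Moreover $\ell$ divides every $r_i$, so $r_i\ge3$.

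A minimal relation among the $\gamma_e$, or among the $\gamma'_e$, is of one of two kinds. Either it equates two indices with the same $i$, or it involves at most one index for each $i$. Since all $r_i\geq2$, in both cases the form $\sum n_e\phi_e$ is not identically zero on the balanced subspace. So a rational, balanced, generic $\phi$ exists. Apply Theorem C with $\psi=\phi$. ∎

**Proof of Corollary B.** Choose a polarization of $A$, and let $S$ be as in Theorem A for its type and $\ell=3$. By Chow's lemma there is a projective variety $S_1$ with a generically finite surjection onto $S$. After a finite extension of $\mathbb C(B)$, the variety $A$ acquires a level structure, and its moduli point lifts to $S_1$. Resolving the resulting rational map gives a smooth projective alteration $B'\to B$ with a morphism $B'\to S$. Pull back $X$, $Y$ and $\overline{\mathcal P}$. ∎
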